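\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{sbprop}[subsubsection]{Proposition}
\newtheorem{sblem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{sbdefn}[subsubsection]{Definition}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Local Uniformization by Complete Intersections\\ for Quasi-Excellent Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the work of Kawasaki and \v{C}esnavi\v{c}ius, quasi-excellent Noetherian schemes have Cohen--Macaulay birational models. We prove that, along any valuation, a quasi-excellent domain has a birational model which is a complete intersection. The dimension and the characteristic are arbitrary, the field of fractions is not extended, and the regular locus is left unchanged. The models can be taken to be defined by triangular systems of equations. We also construct a one-dimensional local domain which has no complete intersection model although its formal fibers are complete intersections.
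\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{A brief summary.}

Let $R$ be a quasi-excellent domain and let $V\supset R$ be a valuation ring of its field of fractions. The local uniformization problem asks for a finitely generated $R$-subalgebra of $V$ which is regular at the center of $V$. In this paper we solve the problem obtained by replacing ``regular'' with ``a complete intersection''.

Our complete intersections have a special shape, which we call \emph{triangular} (\ref{frame}). The basic example is $Q/(f_1,\dots,f_c)$, where $Q$ is a regular local ring with regular system of parameters $z_1,\dots,z_d,\tau_1,\dots,\tau_c$ and
$$f_i\equiv \tau_i^{n_i}\mod (z_1,\dots,z_d,\tau_1,\dots,\tau_{i-1}).$$
Recall that a \emph{G-ring} is a Noetherian ring whose formal fibers are geometrically regular. Quasi-excellent rings are G-rings.

\begin{thm}\label{main}
Let $R$ be a G-ring and let $V$ be a valuation ring which is an $R$-algebra. Then every finite subset of $V$ lies in a finitely generated $R$-subalgebra of $V$ whose local ring at the center of $V$ is a triangular complete intersection.
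\end{thm}

\noindent Thus $V$ is a filtered union of complete intersection local rings essentially of finite type over $R$. The more precise Theorem \ref{precise} also controls the locus which is modified. It gives the following.

\begin{cor}\label{cover}
Let $X$ be a quasi-excellent Noetherian scheme.

(1) Assume that $X$ is integral. There are finitely many proper birational morphisms $X_i\to X$, each an isomorphism over the regular locus of $X$, and open subschemes $W_i\subset X_i$ which are locally complete intersections, such that every valuation of the function field with a center on $X$ has a center on some $W_i$.

(2) There are finitely many $X$-schemes $W_i$ of finite type which are locally complete intersections, such that for every valuation ring $V$, every morphism $\Spec V\to X$ lifts to some $W_i$.
\end{cor}

\noindent We do not patch the $W_i$ into one proper model of $X$, and we make no claim about regular models.

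\subsection{Relation with resolution and Macaulayfication.}

Local uniformization was proved by Zariski for varieties in characteristic zero \cite{Za}. For quasi-excellent domains it follows from resolution of singularities if the ring contains $\Q$ \cite{Te1} or has dimension at most three \cite{CP}. In general, regular models are known after an extension of the field of fractions. This is due to de Jong \cite{dJ} for varieties, with refinements in \cite{KK,Te2}, and to Gabber \cite{ILO} for quasi-excellent schemes. For the resulting approximations of valuation rings by regular local rings, see \cite[\S7]{Ly}.

If the field is kept fixed, Cohen--Macaulay models exist by \cite{Ka,Ce}, and these are even proper. Complete intersections lie between the regular and the Cohen--Macaulay rings, and the existence of complete intersection models is known as the problem of lci-fication (see \cite[\S1]{Ce}). Theorem \ref{main} settles its form along a valuation. As far as we know, for general quasi-excellent domains of dimension at least four in residue characteristic $p$, the Cohen--Macaulay property was the best one available without a field extension.

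\subsection{Relation with the works \cite{KT} and \cite{Po1,Po2,Po3}.}

Kato and Thatte proved that the valuation ring of a finite Galois extension of a Henselian valued field is a filtered union of finite flat complete intersections over the valuation ring of the base \cite[Theorem 6.2]{KT}. Popescu \cite{Po1,Po2,Po3} studies valuation rings and their extensions as limits of complete intersections. In our theorem the base is an arbitrary G-ring, which need not be a quotient of a regular ring.

One step of our proof, Theorem \ref{simple}, is a statement of the same kind as these, for simple extensions of rank one. We prove it in full because we need the shape of the closed fiber and the precise generic fiber. Its treatment of ramification, by adjoining elements of small positive value, is the one used for \cite[Theorem 6.1]{KT}.

\subsection{The hypothesis on formal fibers.}

For Cohen--Macaulay models it is enough that the formal fibers be Cohen--Macaulay and that a suitable openness condition hold \cite{Ce}. The analogous weakening of the hypothesis of Theorem \ref{main} is not possible.

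\begin{thm}\label{formal}
(1) If a Noetherian local ring $R$ satisfies the conclusion of Theorem \ref{main} for all $V$, then the formal fibers of $R$ are locally complete intersections.

(2) There is a one-dimensional Noetherian local domain $R$ with the following properties. Its formal fibers are complete intersections, its normalization $V$ is a discrete valuation ring, and no finitely generated $R$-subalgebra of $V$ is a complete intersection at the center of $V$.
\end{thm}

\subsection{Why triangular rings.}

For regular models, local uniformization reduces to valuations of rank one \cite{NS1}. One uniformizes a coarsening of the valuation and then spreads the result to the center of the valuation. For complete intersections there is an obstruction to this spreading, because a complete intersection over a valued field can have bad reduction (\ref{bad}). Triangular equations can always be made integral by rescaling the variables one after another (\ref{lift}). So the stronger conclusion is what makes the induction on the rank work.

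\subsection{Methodology.}

For a simple extension of valued fields we use key polynomials \cite{Mac,Va,NS2}, in the description by roots which comes from the minimal pairs of \cite{APZ}. We take them as coordinates on a torus and choose an integral model of this torus. This follows Teissier's toric approach to local uniformization \cite{Tei}. Key polynomials are used in \cite{Mae} to compute the cotangent complexes of extensions of real valued fields.

Complete local rings are treated by Weierstrass preparation and induction on the dimension. A local G-ring is compared with its completion modulo the prime ideal of elements of infinite value (cf.\ \cite{HOST}). In order to descend from the completion, we blow up throughout only ideals which contain a power of a fixed element.

\subsection{Outline.}

Section \ref{s:tri} contains the properties of triangular local rings which we need.
In Section \ref{s:val}, we construct models of simple extensions of valued fields.
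In Section \ref{s:mod}, we introduce the modifications and prove two transfer results for them.
Theorem \ref{main} and Corollary \ref{cover} are proved in Section \ref{s:pf}, and Theorem \ref{formal} in Section \ref{s:ff}.

\subsection{Notation.}

The maximal ideal of a local ring $M$ is $\m_M$. Valuations are written additively, and $\Gamma_K$ is the value group of a valued field $K$. Let $T\to V$ be a homomorphism from a ring to a valuation ring. The inverse image of $\m_V$ is the \emph{center} of $V$ on $T$, and $T_V$ denotes the local ring of $T$ at the center. For an ideal $J$ of $T$ and $h\in J$, we write $T[J/h]\subset T[1/h]$ for the corresponding affine chart of the blowing up of $J$. We use freely that algebras essentially of finite type over a G-ring are G-rings \cite[7.4.4]{EGA}.

\section{Triangular local rings}\label{s:tri}

All local rings in this section are Noetherian.

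\subsection{Frames.}

\begin{sbdefn}\label{frame}
A \emph{frame} $(z;\tau)$ of a local ring $M$ consists of a regular sequence $z=(z_1,\dots,z_d)$, a sequence $\tau=(\tau_1,\dots,\tau_c)$, and integers $n_1,\dots,n_c\geq 1$ such that:

(i) $\m_M=(z,\tau)$.

(ii) $\tau_i^{n_i}\in (z,\tau_1,\dots,\tau_{i-1})$ for $1\leq i\leq c$.

(iii) $\len M/(z)=n_1\cdots n_c$.

\noindent We say that $M$ is \emph{triangular} if it has a frame.
\end{sbdefn}

\noindent Regular local rings are triangular, with $c=0$. Triangular local rings are Cohen--Macaulay.

\begin{sblem}\label{system}
Let $Q$ be a regular local ring with regular system of parameters $z_1,\dots,z_d,\tau_1,\dots,\tau_c$. For $1\leq i\leq c$, let $f_i\in Q$ be congruent to a unit times $\tau_i^{n_i}$ modulo $(z,\tau_1,\dots,\tau_{i-1})$, where $n_i\geq1$. Then $f$ is a regular sequence and $(z;\tau)$ is a frame of $Q/(f)$.
\end{sblem}

\begin{proof}
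The sequence $(f,z)$ is a system of parameters, so it is regular. It remains to compute the length, and for this we may assume $d=0$ and $c\geq 1$. Then $f_1$ is a unit times $\tau_1^{n_1}$, so $\tau_1$ is a non-zero-divisor on $Q/(f_2,\dots,f_c)$. Hence
$$\len Q/(f)=n_1\cdot\len Q/(\tau_1,f_2,\dots,f_c),$$
and we conclude by induction, applied to $Q/(\tau_1)$.
\end{proof}

\begin{sbprop}\label{isci}
A triangular local ring is a complete intersection.
\end{sbprop}

\begin{proof}
Since $z$ is a regular sequence, we may replace $M$ by $M/(z)$. By Cohen's structure theorem there is a surjection $O[[T_1,\dots,T_c]]\to M$, $T_i\mapsto\tau_i$, where $O$ is a field or a complete discrete valuation ring with uniformizer $p$. In the second case the kernel contains an element of $p+(T_1,\dots,T_c)$, and we divide by it. In both cases $M=Q/I$, where $Q$ is regular with regular system of parameters $T_1,\dots,T_c$. By (ii), $I$ contains elements $f_1,\dots,f_c$ as in \ref{system}. By (iii), $Q/(f)$ and $M$ have the same length. Hence $I=(f)$.
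\end{proof}

\subsection{Flat homomorphisms.}

\begin{sbprop}\label{flat}
Let $M\to M'$ be a flat local homomorphism.

(1) If $M$ and $M'/\m_MM'$ are triangular, so is $M'$.

(2) If $M'$ has a frame consisting of elements of $M$, then $M$ is triangular.

(3) $M$ is triangular if and only if its completion $\widehat M$ is triangular.
\end{sbprop}

\begin{proof}
(1) Let $(z;\tau)$ be a frame of $M$ and let $(y;\sigma)$ be a lifting of a frame of $M'/\m_MM'$. Then $y$ is a regular sequence and $M'/(y)$ is flat over $M$ \cite[Corollary to Theorem 22.5]{Mat}. So $(y,z)$ is a regular sequence and
$$\len M'/(y,z)=\len M/(z)\cdot\len M'/(\m_M,y).$$
Therefore $(y,z;\tau,\sigma)$ is a frame of $M'$.

(2) The regularity of $z$ and the conditions (i), (ii) descend by faithful flatness. By (i) we have $\m_MM'=\m_{M'}$, so $M/(z)$ and $M'/(z)$ have the same length.

(3) One direction follows from (1). Let $(z;\tau)$ be a frame of $\widehat M$. The ideal $(z)$ is primary to the maximal ideal, so it equals $\q\widehat M$ for an ideal $\q$ of $M$ which is also generated by $d$ elements. These elements form a regular sequence in the Cohen--Macaulay ring $\widehat M$, and we may use them in place of $z$. Since $M/\q=\widehat M/(z)$, we may also choose $\tau$ in $M$. Now apply (2).
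\end{proof}

\section{Simple extensions of valued fields of rank one}\label{s:val}

In this section, $L=K(x)$ is a field with a real valuation $v$ which is non-trivial on $K$. The element $x$ may be algebraic or transcendental over $K$. Let $A\subset B$ be the valuation rings of $K$ and $L$, and let $k=A/\m_A$.

\begin{thm}\label{simple}
Assume one of the following conditions.

(a) $\Gamma_L/\Gamma_K$ is a torsion group.

(b) $x\neq0$, and $v(x)$ has infinite order in $\Gamma_L/\Gamma_K$.

\noindent Then every finite subset $S$ of $B$ lies in a finitely presented $A$-subalgebra $B'$ of $B$ with the following properties.

(i) $B'\otimes_AK=K[x,\Phi(x)^{-1}]$ for some $\Phi\in K[X]$ with $\Phi(x)\neq 0$.

(ii) The local ring of $B'\otimes_Ak$ at the center of $B$ is triangular.
\end{thm}
\noindent (Proof in \ref{pfa} and \ref{pfb}.)

\medskip
\noindent Such a $B'$ is flat over $A$, being torsion free. We may assume $L\neq K$ and $0\notin S$.

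\subsection{Key polynomials.}

Extend $v$ to an algebraic closure of $L$, and let $\bar K$ be the algebraic closure of $K$ in it. For a nonzero $f\in K[X]$, put
$$\delta(f)=\max\{v(x-\beta)\mid \beta\in\bar K,\ f(\beta)=0\},$$
with $\delta(f)=-\infty$ if $f$ is constant. A monic non-constant $\psi\in K[X]$ is a \emph{key polynomial} if $\delta(f)<\delta(\psi)$ for all nonzero $f$ with $\deg f<\deg\psi$. The \emph{$\psi$-expansion} of $f$ is the expression $f=\sum_jc_j\psi^j$ with $\deg c_j<\deg\psi$. The next lemma is standard.

\begin{sblem}\label{expand}
Let $\psi$ be a key polynomial with $\psi(x)\neq0$, and let $f=\sum_j c_j\psi^j$ be the $\psi$-expansion of a nonzero polynomial. Then
$$\min_j v(c_j(x)\psi(x)^j)\leq v(f(x)),$$
with equality if and only if $\delta(f)\leq\delta(\psi)$.
\end{sblem}

\begin{proof}
Put $\delta=\delta(\psi)$ and take a root $\alpha$ of $\psi$ with $v(x-\alpha)=\delta$. For a nonzero $g=\sum_l a_l(X-\alpha)^l\in\bar K[X]$, let $w(g)=\min_l(v(a_l)+l\delta)$, and let $D(g)$ be the largest $l$ at which the minimum is attained. Both $w$ and $D$ send products to sums. For $\beta\in\bar K$, we have $w(X-\beta)=\min(\delta,v(x-\beta))$, and $D(X-\beta)$ is $1$ if $v(x-\beta)\geq\delta$ and $0$ otherwise.

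It follows that $w(g)\leq v(g(x))$, with equality if and only if $\delta(g)\leq\delta$. It also follows that $D(\psi)\geq1$ and that $D(c_j)=0$ for $c_j\neq0$. So the nonzero terms $c_j\psi^j$ have distinct values of $D$, and they cannot cancel. Hence
$$w(f)=\min_jw(c_j\psi^j)=\min_jv(c_j(x)\psi(x)^j).\qedhere$$
\end{proof}

\subsubsection{Exact polynomials.}
Let $\phi_1,\dots,\phi_r\in K[X]$ with $\phi_i(x)\neq0$. Write $K[Y^{\pm}]=K[Y_1^{\pm1},\dots,Y_r^{\pm1}]$, and let $\mathrm{ev}:K[Y^\pm]\to L$ send $Y_i$ to $\phi_i(x)$. A \emph{monomial} is an element $aY^m$ with $a\in K^\times$ and $m\in\Z^r$. Its \emph{weight} is $\mu(aY^m)=v(\mathrm{ev}(aY^m))$. The weight $\mu(F)$ of a Laurent polynomial $F$ is the least weight of its monomials, and $\mu(0)=\infty$. We have $\mu(F)\leq v(\mathrm{ev}(F))$. We call $F$ \emph{exact} if equality holds.

If $x$ is transcendental, put $c=r-1$. If $x$ is algebraic, put $c=r$ and let $\phi_{r+1}$ be the minimal polynomial of $x$.

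\begin{sblem}\label{chain}
Let $\mathcal F\subset K[X]$ be a finite set of nonzero polynomials of degree $<[L:K]$. There are $\phi_1,\dots,\phi_r$ as above, with $\deg\phi_1=1$, such that:

(1) Each $f\in\mathcal F$ equals $F(\phi_1,\dots,\phi_r)$ for an exact polynomial $F$.

(2) For $1\leq i\leq c$, there are exact polynomials $C_{ij}\in K[Y_1,\dots,Y_{i-1}]$ with
$$\phi_{i+1}=\sum_jC_{ij}(\phi_1,\dots,\phi_{i-1})\phi_i^j,\qquad \min_j\mu(C_{ij}Y_i^j)<v(\phi_{i+1}(x)).$$
\end{sblem}

\begin{proof}
We construct the polynomials in decreasing order of degree. Start with $\mathcal G=\mathcal F\cup\{X\}$. If $x$ is algebraic, let $\psi^+$ be its minimal polynomial. If $x$ is transcendental, there is no $\psi^+$ at the first step.

Choose a monic $\psi$ of least degree such that $\delta(\psi)\geq\delta(f)$ for all $f\in\mathcal G$. It is a key polynomial, and its degree is at most the largest degree in $\mathcal G$. In particular $\psi(x)\neq0$, and $\deg\psi<\deg\psi^+$. Since $\psi^+$ is a key polynomial, $\delta(\psi)<\delta(\psi^+)$. By \ref{expand}, equality holds for the $\psi$-expansions of the members of $\mathcal G$, and strict inequality holds for that of $\psi^+$.

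If $\deg\psi=1$, we stop. Otherwise we repeat the step, with $\psi$ in place of $\psi^+$, and with the set consisting of $X$ and the nonzero coefficients of all these expansions in place of $\mathcal G$. The degrees decrease, so the process ends. Number the chosen polynomials starting from the last one.

At the last step all coefficients are constants. Going backwards and substituting, we see that each member of each set $\mathcal G$ is given by an exact polynomial in the $\phi_i$ chosen at that step or later. This gives (1) and (2).
\end{proof}

\subsection{Integral models of the torus.}\label{torus}

Assume (a). For $1\leq i\leq r$, let $e_i$ be the order of $\mu(Y_i)$ modulo the group generated by $\Gamma_K$ and $\mu(Y_1),\dots,\mu(Y_{i-1})$. Choose a monomial $u_i$ of weight $0$ which is the product of $Y_i^{e_i}$ and a monomial in $Y_1,\dots,Y_{i-1}$. By induction on $i$, the monomials of weight $0$ in $Y_1,\dots,Y_i$ form the group $A^\times u_1^\Z\cdots u_i^\Z$.

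\begin{sblem}\label{toric}
Every finite set of monomials of weight $\geq0$ lies in a subring of $K[Y^\pm]$ of the form
$$P=A[u_1^{\pm1},\dots,u_r^{\pm1}][s_1,\dots,s_q]/(s_j^{d_j}-a_jw_j\ ;\ 1\leq j\leq q),$$
where the $s_j$ are monomials of positive weight, the $w_j$ are monomials of weight $0$, $a_j\in\m_A$, and $P\otimes_AK=K[Y^\pm]$.
\end{sblem}

\begin{proof}
Let $\Gamma'$ be the group of weights of monomials, and write $\Gamma'/\Gamma_K=\bigoplus_{j=1}^q\Z/d_j\Z$. Choose monomials $s_j$ of positive weight which give the standard generators. Then $s_j^{d_j}=a_jw_j$ with $a_j$, $w_j$ as stated. The monomials $s^l$ with $0\leq l_j<d_j$ form a basis of $K[Y^\pm]$ over $K[u^\pm]$. So the subring $P=A[u^\pm,s]$ has the stated presentation and generic fiber. It contains all monomials of weight $0$.

If $\Gamma_K$ is discrete, then so is $\Gamma'$. We take $q=1$ and $s_1$ of least positive weight, and then $P$ contains all monomials of weight $\geq0$. If $\Gamma_K$ is dense in $\R$, we multiply the $s_j$ by constants so that $\sum_jd_j\mu(s_j)$ is smaller than every positive weight in the given set. A monomial of positive weight in this set is then of the form $aws^l$ with $\mu(w)=0$, $0\leq l_j<d_j$, and $a\in\m_A$.
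\end{proof}

\subsection{Proof of Theorem \ref{simple} in the case (a).}\label{pfa}

Write each element of $S$ as $f(x)/g(x)$, with $f$ and $g$ of degree $<[L:K]$, and apply \ref{chain} to the set of all these polynomials.

For $1\leq i\leq c$, let $j(i)$ be the least $j$ for which $\mu(C_{ij}Y_i^j)$ is minimal, and let $N_i$ be a monomial of least weight in $C_{i,j(i)}$. Put
$$F_i=\Big(\sum_jC_{ij}Y_i^j-Y_{i+1}\Big)\Big/N_iY_i^{j(i)},$$
where $Y_{r+1}$ means $0$. All monomials of $F_i$ have weight $\geq0$. Since $\phi_1$ is linear, eliminating $Y_2,\dots,Y_r$ shows that $\mathrm{ev}$ induces an isomorphism
\begin{equation}\label{generic}
K[Y^\pm]/(F_1,\dots,F_c)\cong K[x,(\phi_1\cdots\phi_r)(x)^{-1}].
\end{equation}
For $f(x)/g(x)\in S$, let $F$ and $G$ be exact polynomials giving $f$ and $g$, and let $N$ be a monomial of least weight in $G$. By exactness, all monomials of $F/N$ and $G/N$ have weight $\geq0$, and $\mathrm{ev}(G/N)\in B^\times$.

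Take $P$ as in \ref{toric}, containing the monomials of all the $F_i$, $F/N$ and $G/N$. Then $\mathrm{ev}(P)\subset B$. Let $E$ be the local ring of $P\otimes_Ak$ at the center of $B$.

\medskip
\noindent{\bf Claim 1.} The sequence $F_1,\dots,F_c$ is regular in $E$, and $E/(F_1,\dots,F_c)$ is triangular.

\smallskip
\noindent{\it Proof of Claim 1:} Let $\xi_i\neq0$ be the residue class of $\mathrm{ev}(u_i)$. Let $\bar F_i\in k[u^\pm]$ be the reduction of the sum of the monomials of weight $0$ in $F_i$. A monomial of positive weight in $P$ lies in $(\m_A,s_1,\dots,s_q)$, so $F_i\equiv\bar F_i$ modulo this ideal. By \ref{chain} (2) and the choice of $j(i)$,
$$\bar F_i\in k[u_1^{\pm1},\dots,u_{i-1}^{\pm1}][u_i].$$
The constant term of the polynomial $\bar F_i(\xi_1,\dots,\xi_{i-1},u_i)$ is the residue class of $\mathrm{ev}(C_{i,j(i)}/N_i)$. This is nonzero by exactness. Since $\mathrm{ev}(F_i)=0$, the element $\xi_i$ is a root of this nonzero polynomial. Hence $\xi_1,\dots,\xi_c$ are algebraic over $k$.

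For each $i$ such that $\xi_i$ is algebraic, let $\tau_i\in k[u_1,\dots,u_i]$ lift the minimal polynomial of $\xi_i$ over $k[\xi_1,\dots,\xi_{i-1}]$. These $\tau_i$ form a regular system of parameters of the local ring $Q$ of $k[u^\pm]$ at the kernel of $u\mapsto\xi$. For $i\leq c$, the element $\bar F_i$ is congruent to a unit of $Q$ times a positive power of $\tau_i$ modulo $(\tau_1,\dots,\tau_{i-1})$.

We have $E=Q[s_1,\dots,s_q]/(s_1^{d_1},\dots,s_q^{d_q})$. Apply \ref{system} to the regular local ring $Q[s]_{(\m_Q,s)}$, with the parameters in the order $s_1,\dots,s_q,\tau_1,\dots,\tau_c$, and with the equations $s_1^{d_1},\dots,s_q^{d_q},F_1,\dots,F_c$. Here the sequence $z$ is $(\tau_r)$ if $c=r-1$ and $\xi_r$ is algebraic, and is empty otherwise. This proves Claim 1.

\medskip
The $A$-algebra $P$ is flat and finitely presented. By Claim 1 and \cite[11.3.8, 11.3.1]{EGA}, there is $h\in P$ with $\mathrm{ev}(h)\in B^\times$ such that
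$$B'=(P/(F_1,\dots,F_c))[1/h]$$
is flat over $A$. We may assume that $h$ is a multiple of all the elements $G/N$. By flatness and (\ref{generic}), $\mathrm{ev}$ embeds $B'$ in $B$, and (i) holds. The ring $B'$ contains $S$, and (ii) is Claim 1. \qed

\subsection{Proof of Theorem \ref{simple} in the case (b).}\label{pfb}

The terms $ax^j$ of a Laurent polynomial in $x$ have distinct values. So each element of $B$ is a quotient $F/G$, where $F$ and $G$ are sums of terms of value $\geq0$ and $v(G)=0$. It suffices to find a finitely presented $A$-subalgebra $P\subset B$ which contains finitely many given terms of value $\geq0$, satisfies (ii), and has generic fiber $K[x^{\pm1}]$. Then $B'$ is obtained by inverting the denominators $G$. We may assume that the exponents $j=1$ and $j=-1$ occur among the given terms.

Suppose that $\Gamma_K$ is dense. Take $a,b\in K^\times$ with $v(a)<v(x)<v(b)$, and put $U=x/a$, $W=b/x$. The given terms with $j\neq0$ have positive value. So they lie in
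$$P=A[U,W]/(UW-b/a)$$
if $v(a)$ and $v(b)$ are close enough to $v(x)$.

Suppose that $A$ is discrete, with uniformizer $t$. The group $t^\Z x^\Z$ embeds in $\R$ by $v$. By the Euclidean algorithm, it has a basis $U,W$ of positive values such that $t$ and the given terms are, up to units of $A$, products of non-negative powers of $U$ and $W$. Write $t=U^mW^n$. Then $m$ and $n$ are coprime. They are both positive, because the exponents $1$ and $-1$ both occur. We take
$$P=A[U,W]/(U^mW^n-t).$$

In both cases $P$ is flat over $A$ with generic fiber $K[x^{\pm1}]$. Its closed fiber is $k[U,W]/(U^mW^n)$, with $m=n=1$ in the first case, and the center is the origin. Since $U^mW^n\equiv W^{m+n}$ modulo $U-W$, the property (ii) follows from \ref{system}. \qed

\section{Modifications along a valuation}\label{s:mod}

\subsection{Definition and basic properties.}

Let $T$ be a Noetherian ring, let $T\to V$ be a homomorphism to a valuation ring, and let $\p$ be its kernel. Let $\pi\in T\smallsetminus\p$.

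\begin{sbdefn}
A \emph{$\pi$-modification} of $T$ is a finitely generated $T$-subalgebra $T'$ of $T[1/h]$, for some $h\in T\smallsetminus\p$, such that $T'$ maps into $V$ and $h$ divides a power of $\pi$ in $T'$. We call it \emph{triangular} if the local ring $T'_V$ is triangular.
\end{sbdefn}

\begin{sblem}\label{basic}
(1) The $\pi$-modifications of $T$ are the rings $T[J/h]$, where $J$ is an ideal containing a power of $\pi$ and $h\in J$ generates $JV$. The local ring $T[J/h]_V$ depends only on $J$.

(2) A $\pi$-modification of a $\pi$-modification of $T$ is a $\pi$-modification of $T$. If $\pi'$ divides a power of $\pi$ in $T$, every $\pi'$-modification is a $\pi$-modification.

(3) If $\p=0$ and $V[1/\pi]$ is a field, every finite subset of $V\cap\Frac T$ lies in a $\pi$-modification.

(4) Let $T'$ be a $\pi$-modification and let $\p'$ be the kernel of $T'\to V$. Then $T'_{\p'}=T_\p$, and $T'/\p'$ is a $\pi$-modification of $T/\p$. Every $\pi$-modification of $T/\p$ arises in this way.
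\end{sblem}

\begin{proof}
(1) After replacing $h$ by a power, we have $T'=T[g_1/h,\dots,g_n/h]$, and $\pi^N/h\in T'$ for some $N$. Take $J=(h,g_1,\dots,g_n,\pi^N)$. The converse is clear. The ring $T[J/h]_V$ is the local ring of the blowing up of $J$ at the image of the closed point under the unique lifting of $\Spec V\to\Spec T$.

(2) Let $T'\subset T[1/h]$ and $T''\subset T'[1/h']$, and write $h'=g/h^n$ with $g\in T$. As $h$ is a non-zero-divisor in $T'[1/h']$, we have $T''\subset T[1/(gh)]$. The element $gh=h'h^{n+1}$ divides a power of $\pi$ in $T''$. The second assertion is clear.

(3) Write the elements as $g_i/h$, and adjoin them together with $\pi^N/h$ for large $N$.

(4) The first assertions are clear. For the last one, lift $h$ and generators of $J$ to $T$, and add the power of $\pi$ contained in $J$ to the generators.
\end{proof}

\subsection{Lifting from a quotient.}

\begin{sbprop}\label{lift}
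Assume that $V[1/\pi]$ is a field and that $T_\p$ is triangular. Assume that every $\pi$-modification of $T/\p$ has a triangular $\pi$-modification. Then $T$ has a triangular $\pi$-modification.
\end{sbprop}

\begin{proof}
Choose a frame $(z;\tau)$ of $T_\p$ consisting of elements of $\p$, with exponents $n_1,\dots,n_c$. There is $a\in T\smallsetminus\p$ such that the relations
\begin{equation}\label{relations}
\p=(z,\tau),\qquad\tau_i^{n_i}\in(z,\tau_1,\dots,\tau_{i-1})
\end{equation}
hold in $T[1/a]$. Replacing $T$ by $T[\pi^n/a]$ with $n$ large, we may assume that they hold in $T[1/\pi]$. They then hold in $T'[1/\pi]$ for every $\pi$-modification $T'$, because $T'[1/\pi]$ is a localization of $T[1/\pi]$. So by \ref{basic} (2), (4) and the hypothesis, we may also assume that $\bar M=(T/\p)_V$ is triangular.

Choose $N$ such that, in $T$,
$$\pi^N\p\subset(z,\tau),\qquad \pi^N\tau_i^{n_i}\in(z,\tau_1,\dots,\tau_{i-1})\quad(1\leq i\leq c).$$
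Define $N_c=N$ and $N_{i-1}=N+n_iN_i$ for $i=c,\dots,1$. Put
$$z'_j=z_j/\pi^{N_0},\qquad\tau'_i=\tau_i/\pi^{N_i},\qquad T'=T[z',\tau']\subset T[1/\pi].$$
The new elements map to $0$ in $V$. So $T'$ is a $\pi$-modification, and $T'/\p'=T/\p$. By the choice of the $N_i$, the relations (\ref{relations}) hold in $T'$ itself for $\p'$, $z'$, $\tau'$. Let $M=T'_V$ and $\ell=n_1\cdots n_c$.

\medskip
\noindent{\bf Claim 2.} The $M$-module $M/(z')$ has a filtration with $\ell$ successive quotients, all isomorphic to $\bar M$.

\smallskip
\noindent{\it Proof of Claim 2:} The powers of $\tau'_1$ give a filtration of $M/(z')$ with $n_1$ steps, each a quotient of $M/(z',\tau'_1)$. Refining it by the powers of $\tau'_2$, and so on, we obtain a filtration with $\ell$ steps, each a quotient of $M/(z',\tau')=\bar M$. The localization of $M/(z')$ at $\p'$ is $T_\p/(z)$, which has length $\ell$. So each step has rank one over the domain $\bar M$, and is therefore isomorphic to $\bar M$.

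\medskip
By Claim 2, $M/(z')$ injects into its localization at $\p'$. The natural surjection
$$(M/(z'))[Z_1,\dots,Z_d]\longrightarrow \bigoplus_{n\geq0}(z')^n/(z')^{n+1}$$
is injective after this localization, so it is injective. Hence $z'$ is a regular sequence in $M$ \cite[Theorem 16.3]{Mat}.

Lift a frame of $\bar M$ to sequences $(y;\sigma)$ in $M$. By Claim 2, $y$ is a regular sequence on $M/(z')$, and $\len M/(z',y)=\ell\cdot\len\bar M/(y)$. Thus $(z',y;\tau',\sigma)$ is a frame of $M$.
\end{proof}

\subsection{Extending the field in rank one.}\label{rankone}

Let $V$ have rank one. Let $R\subset V$ be a Noetherian subring which contains a nonzero element $\varpi\in\m_V$. For a subfield $K$ of $\Frac V$ which is finitely generated over $\Frac R$, consider the following property.

\medskip
\noindent $U(R,K)$: Every finitely generated $R$-subalgebra $T\subset V$ with field of fractions $K$ has a triangular $\pi$-modification, for every nonzero $\pi\in T\cap\m_V$.
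\medskip

\noindent It is enough to check this for $\pi=\varpi$. Indeed, for large $N$, the ring $T[\pi^N/\varpi]$ is a $\pi$-modification of $T$ in which $\varpi$ divides $\pi^N$, and \ref{basic} (2) applies.

\begin{sbprop}\label{ascent}
Let $L\subset\Frac V$ be a finitely generated extension of $K$. Then $U(R,K)$ implies $U(R,L)$.
\end{sbprop}

\begin{proof}
We may assume that $L/K$ is simple. If some $t\in L^\times$ has value of infinite order modulo $\Gamma_K$, then $L$ is algebraic over $K(t)$, and we insert this field. So we may assume that $L=K(x)$, with $x\in V$, satisfies (a) or (b) of Theorem \ref{simple}.

Let $A=V\cap K$, and choose a finitely generated $R$-subalgebra $T_0\subset A$ with field of fractions $K$. Let $T\subset V$ be finitely generated over $R$, with field of fractions $L$. By \ref{basic} (2), (3), we may assume $T\supset T_0[x]$. Take $B'\supset T$ and $\Phi$ as in Theorem \ref{simple}. We may assume $\Phi\in T_0[X]$.

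By \ref{basic} (3), $A$ is the filtered union of the $\varpi$-modifications $T_\lambda$ of $T_0$. By \cite[8.8.2, 11.2.6]{EGA}, there are one of them, $T_1$, and a flat finitely generated $T_1$-algebra $B_1$, such that $B_1\otimes_{T_1}A=B'$. For $T_\lambda\supset T_1$, put $B_\lambda=B_1\otimes_{T_1}T_\lambda$. By flatness the $B_\lambda$ are subrings of $B'$, and their union is $B'$. We may assume $T\subset B_1$.

\medskip
\noindent{\bf Claim 3.} For large $\lambda$, the ring $B_\lambda$ is a $\varpi$-modification of $T$.

\smallskip
\noindent{\it Proof of Claim 3:} By Theorem \ref{simple} (i), $B_1\subset T_0[x,1/(a\Phi(x))]$ for some nonzero $a\in T_0$. The element $a\Phi(x)$ is a unit of $B'\otimes_AK=B'[1/\varpi]$. So it divides a power of $\varpi$ in $B_\lambda$ for large $\lambda$. Also $T_\lambda\subset T_0[1/h]$ for some $h\in T_0$ which divides a power of $\varpi$ in $T_\lambda$. Hence $B_\lambda\subset T[1/(ha\Phi(x))]$, and $ha\Phi(x)$ divides a power of $\varpi$ in $B_\lambda$.

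\medskip
Let $E_\lambda$ be the closed fiber of the flat local homomorphism $(T_\lambda)_V\to(B_\lambda)_V$, and let $E$ be the local ring in Theorem \ref{simple} (ii). The ring $E$ is obtained from $E_\lambda$ by extending the ground field to $k$ and localizing. So $E_\lambda\to E$ is flat and local, and $E$ is the union of the $E_\lambda$. By \ref{flat} (2), $E_\lambda$ is triangular for large $\lambda$.

By $U(R,K)$ and \ref{basic} (2), there are arbitrarily large $\lambda$ for which $(T_\lambda)_V$ is triangular. For such $\lambda$, the ring $(B_\lambda)_V$ is triangular by \ref{flat} (1).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:pf}

In this section we prove the following theorem, and we deduce Theorem \ref{main} and Corollary \ref{cover} from it in \ref{deduce}.

\begin{thm}\label{precise}
Let $T$ be a G-ring, let $T\to V$ be a homomorphism to a valuation ring, and let $\pi\in T$ have nonzero image in $V$. Assume that $T$ is triangular at the center of $V[1/\pi]$; this holds, for example, if $T[1/\pi]$ is regular. Then $T$ has a triangular $\pi$-modification.
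\end{thm}
\noindent (Proof in \ref{sscomplete}--\ref{ssgeneral}.)

\subsection{Complete local rings.}\label{sscomplete}

\begin{sbprop}\label{complete}
Let $R$ be a complete Noetherian local domain of dimension $d\geq1$, dominated by a valuation ring $V$ of rank one. Then $U(R,L)$ holds for every finitely generated extension $L$ of $\Frac R$ in $\Frac V$.
\end{sbprop}

\begin{proof}
We use induction on $d$. By Cohen's structure theorem, $R$ is finite over a subring $O[[x_1,\dots,x_{d-1}]]$, where $O$ is a complete discrete valuation ring. We may replace $R$ by this subring. By \ref{ascent}, it suffices to prove $U(R,\Frac R)$. If $d=1$, this is clear, because $V\cap\Frac R=R$ is regular.

Let $d\geq2$, and take $\varpi=x=x_{d-1}$. Let $T=R[f_1/f_0,\dots,f_n/f_0]\subset V$, with nonzero $f_i\in R$. Let $t$ be a uniformizer of $O$, and write $f_i=t^{a_i}f'_i$ with $t\nmid f'_i$. After replacing $x_j$ by $x_j+x^{N_j}$ for $j\leq d-2$, with suitable $N_j$, the product of the $f'_i$ is nonzero modulo $(t,x_1,\dots,x_{d-2})$. Put
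$$R_1=O[[x_1,\dots,x_{d-2}]],\qquad D=R_1[x].$$
By Weierstrass preparation, $f_i$ is a unit of $R$ times an element $g_i\in D$.

Let $T_D=D[g_1/g_0,\dots,g_n/g_0]$. Since $R$ is flat over $D$, we have $T=T_D\otimes_DR$. By the induction hypothesis for $R_1$, the ring $T_D$ has a triangular $x$-modification $T'_D$. Then $T'=T'_D\otimes_DR$ is an $x$-modification of $T$. The center of $V$ on $D$ is $\n=(\m_{R_1},x)$, and $R/\n R=D/\n$. So the closed fiber of the flat local homomorphism $(T'_D)_V\to T'_V$ is a field. By \ref{flat} (1), $T'_V$ is triangular.
\end{proof}

\subsection{Descent from the completion.}

\begin{sbprop}\label{descent}
Let $T$ be a G-ring which is a domain, and let $V\supset T$ be a valuation ring of rank one of $K=\Frac T$. Then $T$ has a triangular $\pi$-modification for every nonzero $\pi\in T\cap\m_V$.
\end{sbprop}

\begin{proof}
Let $R=T_V$. An ideal of $R$ containing a power of $\pi$ is extended from such an ideal of $T$. So by \ref{basic} (1), it suffices to find a triangular $\pi$-modification of $R$.

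Take $N$ with $\m_R^N\subset\pi V$. Put $T_1=R[(\m_R^N+\pi R)/\pi]$ and $T_1^*=T_1\otimes_R\widehat R$. The homomorphism $T_1\to T_1^*$ is flat. Since $\m_R^N\subset\pi T_1$, it induces isomorphisms
\begin{equation}\label{modpi}
T_1/\pi^nT_1\cong T_1^*/\pi^nT_1^*\qquad(n\geq1).
\end{equation}

The completion $\widehat V$ of $V$ is a valuation ring of rank one. The inclusion $R\to V$ extends by continuity to a local homomorphism $\widehat R\to\widehat V$, and we obtain $T_1^*\to\widehat V$. Let $\p$ be its kernel. Since $\p\cap R=0$, the ring $(T_1^*)_\p$ is a localization of the formal fiber $K\otimes_R\widehat R$. Hence it is regular.

The ring $T_1^*/\p$ is finitely generated over the image of $\widehat R$, which is a complete local domain of positive dimension dominated by $\widehat V$. By \ref{complete}, the hypotheses of \ref{lift} hold for $T_1^*\to\widehat V$. So $T_1^*$ has a triangular $\pi$-modification, given by an ideal $J^*$ containing a power of $\pi$.

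By (\ref{modpi}), $J^*=JT_1^*$ for an ideal $J$ of $T_1$ containing the same power of $\pi$. Take $h\in J$ which generates $JV$. By flatness, $T_1[J/h]\otimes_{T_1}T_1^*=T_1^*[J^*/h]$. By (\ref{modpi}), the local rings of $T_1[J/h]$ and $T_1^*[J^*/h]$ at the centers have the same completion. The second one is triangular by \ref{basic} (1). So the first one is triangular by \ref{flat} (3).
\end{proof}

\subsection{Valuations of arbitrary rank.}\label{ssgeneral}

We now prove Theorem \ref{precise}.

\begin{proof}
Let $\mathfrak P\subset V$ be the maximal ideal of $V[1/\pi]$, let $\p$ be its inverse image in $T$, and let $\kappa(\p)=\Frac(T/\p)$. An element of $V[1/\pi]$ lies in $V$ if and only if its residue class lies in $V/\mathfrak P$. So replacing $V$ by $(V/\mathfrak P)\cap\kappa(\p)$ changes neither the $\pi$-modifications nor their centers.

After this replacement, $\p$ is the kernel of $T\to V$, the ring $T_\p$ is triangular, and $V[1/\pi]=\kappa(\p)$. The valuation ring $V$ dominates a Noetherian local domain with the same field of fractions, so its rank $n$ is finite \cite[Theorem 1]{Ab}. We use induction on $n$.

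If $n=0$, the center is $\p$ and there is nothing to prove. Let $n\geq1$. By \ref{lift}, we may assume $\p=0$. The case $n=1$ is then \ref{descent}.

Let $n\geq2$, and let $\mathfrak Q$ be the prime ideal of height one of $V$. It contains $\pi$. By \ref{descent}, there is an ideal $J$ containing a power of $\pi$ whose blowing up is triangular at the center of $V_{\mathfrak Q}$. Choose $h\in J$ which generates $JV$. Replacing $T$ by $T[J/h]$, we may assume that $T$ is triangular at $\q=T\cap\mathfrak Q$.

If $\q$ is the center of $V$, we are done. Otherwise, the prime ideals of $V$ contract to a finite chain of prime ideals of $T$. Let $\q'$ be the successor of $\q$ in this chain, and take $\pi'\in\q'\smallsetminus\q$. Then the center of $V[1/\pi']$ on $T$ is $\q$. Since $\pi\in\mathfrak Q$ and $\pi'\notin\mathfrak Q$, the ring $T'=T[\pi/\pi']$ is a $\pi$-modification of $T$. Its local ring at the center of $V[1/\pi']$ is still $T_\q$.

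The maximal ideal of $V[1/\pi']$ contains $\mathfrak Q$. So the rank attached to $(T',V,\pi')$ in the first paragraph is less than $n$. By induction, $T'$ has a triangular $\pi'$-modification. By \ref{basic} (2), it is a $\pi$-modification of $T$.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cover}.}\label{deduce}

\subsubsection{Proof of Theorem \ref{main}.}
Let $T$ be the $R$-subalgebra of $V$ generated by the given finite set. We may replace $V$ by $V\cap\Frac T$, which has finite rank. If $V$ is a field, so is $T_V$. Otherwise, take a nonzero element of the prime ideal of height one of $V$ and clear its denominator. This gives $\pi\in T$ with $V[1/\pi]=\Frac T$. Now apply Theorem \ref{precise} and \ref{isci}. \qed

\subsubsection{Proof of Corollary \ref{cover}.}
(1) Let $U$ be the regular locus of $X$, and let $\mathcal I$ be the ideal of the reduced complement. Let $V$ be a valuation ring of the function field with center in an affine open subscheme $\Spec R$. Take $\pi\in I=\mathcal I(\Spec R)$ which generates $IV$, and put $T=R[I/\pi]$. Then $T[1/\pi]=R[1/\pi]$ is regular. Theorem \ref{precise} gives an ideal $J$ of $T$, containing a power of $\pi$, whose blowing up is a complete intersection at the center of $V$.

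Extend $J$ to a coherent ideal on the blowing up of $\mathcal I$ which contains a power of the exceptional ideal, and blow it up. We obtain a proper birational morphism $X_V\to X$ which is an isomorphism over $U$. The complete intersection locus $W_V$ of $X_V$ contains the center of $V$. It is open, because $X_V$ is quasi-excellent \cite{GM}. The valuations with center on $W_V$ form an open subset of the Zariski--Riemann space of $X$. This space is quasi-compact, so finitely many $W_V$ suffice.

(2) By Noetherian induction, we may assume that $X$ is integral and that the assertion holds for $X\smallsetminus U$. It remains to treat a morphism $\Spec V\to X$ which sends the generic point into $U$. Take $W_i\subset X_i$ as constructed in (1), and let $X'$ be the closure of $U$ in the fiber product of the $X_i$ over $X$. Every point of $X'$ is the center of a valuation of the function field, so the inverse images of the $W_i$ cover $X'$. By properness, $\Spec V\to X$ lifts to $X'$. The lifting lands in one of these inverse images. \qed

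\section{Formal fibers}\label{s:ff}

In this section we prove Theorem \ref{formal}.

\subsection{Proof of Theorem \ref{formal} (1).}

Let $\q$ be a prime ideal of $\widehat R$. Replacing $R$ by $R/(\q\cap R)$, we may assume that $R$ is a domain and $\q\cap R=0$. We must show that $\widehat R_\q$ is a complete intersection.

Take a valuation ring $V'$ dominating $\widehat R/\q$, and let $V=V'\cap\Frac R$. Let $T\subset V$ be a finitely generated $R$-subalgebra such that $T_V$ is a complete intersection. The local ring $(T\otimes_R\widehat R)_{V'}$ has the same completion as $T_V$, so it is a complete intersection. Its localization at the kernel of the map to $V'$ is $\widehat R_\q$. This is a complete intersection by \cite{Av}. \qed

\subsection{A complete intersection with bad reduction.}

Let $O=\Q[[t]]$ and $F=\Q((t))$. Put
$$q_1=yz+tx^2,\qquad q_2=zx+ty^2,\qquad q_3=xy+tz^2,\qquad H=F[x,y,z]/(q_1,q_2,q_3).$$
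The $q_i$ have no common zero other than the origin. Indeed, if one coordinate of a common zero vanishes, then all do. If none vanishes, multiplying the three equations $yz=-tx^2$, $zx=-ty^2$, $xy=-tz^2$ gives $1=-t^3$. So $H$ is a local complete intersection of dimension $8$ over $F$.

\begin{sbprop}\label{bad}
No finite $O$-subalgebra $C$ of $H$ with $C[1/t]=H$ is a complete intersection.
\end{sbprop}

\begin{proof}
We use two invariants of a triple $Q=(Q_1,Q_2,Q_3)$ of ternary quadratic forms. The first is the resultant $\Res(Q)$. The second, $\Sigma(Q)$, is the Aronhold invariant of the cubic form $\det(\partial Q_i/\partial x_j)$. Recall that the Aronhold invariant of ternary cubics has degree $4$, has rational coefficients, and does not vanish at $xyz$ \cite[\S10.3]{Do}.

Both $\Res$ and $\Sigma$ are homogeneous of degree $12$. They are invariant under $SL_3\times SL_3$, acting on the variables and on the triple. Hence $\Sigma/\Res$ is invariant under $GL_3\times GL_3$. Modulo $t$, the triple $q$ is $(yz,zx,xy)$, which has a non-trivial common zero and has Jacobian determinant $2xyz$. Therefore
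\begin{equation}\label{pole}
\Sigma(q)/\Res(q)\notin O.
\end{equation}

Suppose that $C$ is a complete intersection. We have $C=O\oplus I$, where $I$ is the nilradical. The ring $C/tC$ is a local complete intersection of length $8$. Its embedding dimension $e$ is the minimal number of generators of the $O$-module $I/I^2$, and this module has rank $3$. By \cite[Corollary 12.4]{Fu}, the length of $C/tC$ is at least $2^e$, and equality forces the quadratic parts of its $e$ equations to have no non-trivial common zero. So $e=3$, the module $I/I^2$ is free, and equality holds.

Choosing three generators of $I$, we get $C=O[[X,Y,Z]]/(f_1,f_2,f_3)$ with $f_i\in(X,Y,Z)^2$. The triple $Q$ of quadratic parts of the $f_i$ satisfies $\Res(Q)\in O^\times$. Hence $\Sigma(Q)/\Res(Q)\in O$.

The $Q_i$ are linearly independent over $F$. They lie in the kernel of $\mathrm{Sym}^2(\m_H/\m_H^2)\to\m_H^2/\m_H^3$, which is spanned by the $q_i$. So $Q$ and $q$ are in the same orbit of $GL_3(F)\times GL_3(F)$. This contradicts (\ref{pole}).
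\end{proof}

\subsection{Proof of Theorem \ref{formal} (2).}

Let $C_0$ be the image of $O[x,y,z]$ in $H$. It is a complete Noetherian local ring of dimension one and depth one. By a theorem of Lech \cite{Le}, a complete Noetherian local ring of positive depth which contains $\Q$ is the completion of a Noetherian local domain. Let $R$ be such a domain with $\widehat R\cong C_0$.

A nonzero element $a\in\m_R$ is a parameter of $C_0$, so $\Frac R\otimes_RC_0=C_0[1/a]=H$. Thus the formal fibers of $R$ are a field and the complete intersection $H$.

Let $T\subset\Frac R$ be a finite $R$-subalgebra. Then $T\otimes_RC_0$ is a finite $O$-subalgebra of $H$ containing $C_0$. It is local, since $H$ has no non-trivial idempotent. So $T$ is local, with completion $T\otimes_RC_0$. By \ref{bad}, $T$ is not a complete intersection.

The normalization $V$ of $R$ is the union of these local rings $T$, so it is local. By the Krull--Akizuki theorem it is a discrete valuation ring. Its finitely generated $R$-subalgebras are exactly the rings $T$ above. \qed

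\end{document}
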